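\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\X{\mathcal{X}}
\def\q{/\!/}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title[Boundaries of character varieties and outer space]{Contractible boundaries of character varieties and outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dual boundary complex of the character variety of a closed surface is predicted to be a sphere. We show that for a free group $F_g$, $g \geq 2$, and any connected non-abelian reductive group $G$, it is contractible. The same holds for generically completely reducible components of the character variety of any free product, unless the component is the product of the varieties of the two factors. The proof is an explicit contraction of a space of valuations, and it needs no control of singularities. It also gives a contractible $Out(F_g)$-space of valuations for each $G$. For $G = SL_2(\C)$ this space retracts onto outer space, which yields a new proof of the theorem of Culler and Vogtmann. Finally, we show that the valuations coming from outer space are very far from separating words: a typical word of length $L$ shares all of its translation lengths with $(2g-1)^{L - o(L)}$ others.
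\end{abstract}

\maketitle

\section{Introduction}

Morgan and Shalen \cite{MS} showed that the behavior of a character variety at infinity is recorded by valuations, and that in rank one these valuations give actions on trees. For the free group $F_g$, Manon \cite{M} embeds the cone $\hat{O}(g)$ over the outer space of Culler and Vogtmann \cite{CV} into the space of valuations on $\C[\X(F_g, SL_2(\C))]$. He also realizes each of its cells in the boundary of a projective compactification. In this paper we ask how much of the boundary outer space accounts for. We find that it accounts for the whole homotopy type, and for very little of the information carried by a word.

The homotopy type in question is that of the dual boundary complex. Let $X$ be an irreducible complex affine variety. Choose a projective resolution of singularities $\tilde{X} \to X$, and a smooth projective compactification of $\tilde{X}$ whose boundary is a simple normal crossings divisor. We let $\D(X)$ be the dual complex of this divisor; our statements hold for every such choice. Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, \cite{Si} conjectured that this complex is a homotopy sphere for the character variety of a surface which is closed, or has all of its boundary conjugacy classes fixed. See \cite{Si}, \cite{Su} and \cite{HS} for results on this conjecture.

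Our first theorem shows that a free splitting of the group has the opposite effect. Let $G$ be a connected complex reductive group, and let $\Gamma_1, \Gamma_2$ be finitely generated groups. Let $R_i \subset \Hom(\Gamma_i, G)$ be closed, irreducible subvarieties which are stable under conjugation. Then $R_1 \times R_2$ is a subvariety of $\Hom(\Gamma_1 * \Gamma_2, G)$, and every irreducible component has this form. We form the $GIT$ quotients
\begin{equation}
X = (R_1 \times R_2) \q G, \qquad X_i = R_i \q G.
\end{equation}
Recall that a representation is completely reducible if its orbit is closed. It is irreducible if, in addition, its stabilizer is finite modulo the center of $G$ (see \cite{Ri}).

\begin{theorem}\label{mainproduct}
Suppose that a general point of $R_1 \times R_2$ is completely reducible. Then either the restriction map $X \to X_1 \times X_2$ is an isomorphism, or $\D(X)$ is contractible.
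\end{theorem}

\begin{corollary}\label{maincases}
The complex $\D(X)$ is contractible in each of the following cases.
\begin{enumerate}
\item $X = \X(F_g, G) = G^g \q G$, where $g \geq 2$ and $G$ is not abelian.
\item $G$ is simple, and $R_1 \times R_2$ contains an irreducible representation whose restrictions to $\Gamma_1$ and $\Gamma_2$ are both non-central.
\end{enumerate}
\end{corollary}

The $R_i$ may be products of closures of conjugacy classes with copies of $G$. So Theorem \ref{mainproduct} also applies to relative character varieties of punctured surfaces when at least one boundary class is left free.

Compactifications of $\X(F_g, G)$ are constructed in \cite{M}, \cite{BLR} and \cite{CuM}, but they are singular in general, so they do not compute $\D(X)$ directly. For free groups one could try to combine them with Nakamura's theorem \cite{N} on dual complexes of weak log Fano pairs. For a general free product such methods are not available, as the factors can have essentially arbitrary singularities \cite{KM}.

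Next we use the same method to attach an outer space to each $G$. Fix $g \geq 2$ and an irreducible representation $V$ of $G$ with $\dim V > 1$. For $\omega \in F_g$, let $|\omega|$ be the cyclically reduced length, and let $\tau_{\omega} \in \C[\X(F_g, G)]$ be the trace of $\omega$ on $V$. As in \cite{M}, valuations follow the MAX convention, so they behave like degrees. We write $\Val(X)$ for the space of real valuations on $\C[X]$ (see Section \ref{valuations}), and we set
\begin{equation}
\mathcal{O}(g, V) = \Big\{ v \in \Val(\X(F_g, G)) \ \Big| \ \inf_{\omega \neq 1} \frac{v(\tau_{\omega})}{|\omega|} > 0 \Big\}.
\end{equation}

\begin{theorem}\label{mainouter}
The space $\mathcal{O}(g, V)$ is contractible, and $Out(F_g)$ acts on it with finite stabilizers. For $G = SL_2(\C)$ and $V = \C^2$, the cone over outer space $\hat{O}(g)$ is a retract of $\mathcal{O}(g, V)$.
\end{theorem}

In particular outer space is contractible. This is the theorem of Culler and Vogtmann \cite{CV}, and only the proof is new. Our contraction can be regarded as an algebraic counterpart of the unfolding of trees due to Skora, see \cite{GL}. It also follows that Manon's embedding is a homotopy equivalence from $\hat{O}(g)$ to the space of all valuations centered at infinity.

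Theorems \ref{mainproduct} and \ref{mainouter} come from one statement about quotients. We write $v \leq v'$ if $v(f) \leq v'(f)$ for all $f \in \C[X]$. We call $\mathcal{U} \subset \Val(X)$ an \emph{upper cone} if it is stable under multiplication by $\R_{>0}$, and $v \in \mathcal{U}$, $v \leq v'$ imply $v' \in \mathcal{U}$.

\begin{theorem}\label{maincone}
Let $G$ act on an irreducible affine variety $R$ with closed general orbits, and let $X = R \q G$. Let $\alpha: R \times \C \to R$ be a morphism with $\alpha(\rho, 0) = \rho$, and define $v_{\alpha} \in \Val(X)$ by $v_{\alpha}(f) = \deg_t f(\alpha(\rho, t))$ for general $\rho$. Then every upper cone which contains $v_{\alpha}$ is contractible.
\end{theorem}

The family $\alpha$ is not required to commute with $G$, so it need not descend to $X$. Contracting along Gauss valuations is an idea of Berkovich \cite{Ber}, which Thuillier \cite{T} applied to dual complexes. The case $X = Y \times \C$ with $G$ trivial recovers Simpson's observation \cite{Si} that $\D(Y \times \C)$ is contractible. The step we add is a continuous way to lift valuations from $X$ to $R$, which exists even when $R \to X$ has no rational section. It rests on a theorem of Chernousov, Gille and Reichstein \cite{CGR}.

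Our last theorem concerns what outer space misses. Let $d_{\omega}: \hat{O}(g) \to \R$ be the length function of $\omega$. By \cite[Theorem 1.1]{M}, it lists the values of Manon's valuations on the $SL_2(\C)$ trace of $\omega$. Kapovich, Levitt, Schupp and Shpilrain \cite{KLSS} call two words \emph{translation equivalent} if their length functions agree. The examples in \cite{KLSS} and \cite{Lee} are words of special forms, and Leininger \cite{Le} studies the analogous relation on surfaces. We show that very large equivalence classes are typical.

\begin{theorem}\label{mainlength}
For each $g \geq 2$ there is an $a > 0$ such that the following holds for large $L$. Apart from a proportion $O(L^{-a})$, the cyclically reduced words of length $L$ in $F_g$ lie in at most $\exp(L^{1-a})$ translation equivalence classes. Each of these classes contains at least $(2g-1)^L \exp(-2L^{1-a})$ cyclically reduced words of length $L$.
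\end{theorem}

These results fall short of a description of the Morgan--Shalen boundary itself. That space is a quotient of the space of valuations at infinity, and we do not know whether our contraction descends to it. We also do not solve the problem, going back to Horowitz \cite{H}, of describing the words with a given trace. Theorem \ref{mainlength} suggests that the values of outer space valuations on traces are too coarse for that purpose.

\tableofcontents

\section{Valuations and dual complexes}\label{valuations}

In this section we fix our conventions on valuations, and we recall that $\D(X)$ is a retract of a space of valuations.

\subsection{Spaces of valuations}

For a $\C$-domain $A$, we let $\Val(A)$ be the set of functions $v: A \setminus \{0\} \to \R$ which satisfy:
\begin{enumerate}
\item $v(fh) = v(f) + v(h)$,
\item $v(f + h) \leq \max\{v(f), v(h)\}$, where $v(0) = -\infty$, and
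\item $v(c) = 0$ for $c \in \C^*$.
\end{enumerate}
We give $\Val(A)$ the topology of pointwise convergence. Each $v$ extends uniquely to the fraction field $K$ of $A$, and this identifies the spaces $\Val(A)$ and $\Val(K)$. For an irreducible affine variety $X$, the space $\Val(X) = \Val(\C[X])$ is the part of the analytification $X^{an}$ lying over the generic point. The valuations at infinity form the subspace
\begin{equation}
\Val_{\infty}(X) = \{v \in \Val(X) \mid v(f) > 0 \text{ for some } f \in \C[X]\}.
\end{equation}
These are the valuations with no center on $X$. Notice that $\Val_{\infty}(X)$ is an upper cone.

\subsection{The dual boundary complex}

The following is standard, see \cite{T} and \cite[Sections 3 and 4]{JM}.

\begin{proposition}\label{retract}
The space $\D(X) \times \R_{>0}$ is a retract of $\Val_{\infty}(X)$. In particular, if $\Val_{\infty}(X)$ is contractible then so is $\D(X)$.
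\end{proposition}

\begin{proof}
Let $\bar{X}$ be the compactification of $\tilde{X}$, with boundary $D = \bigcup_{i \in I} D_i$. Blowing up strata subdivides $\D(X)$, so we may assume that all non-empty intersections of the $D_i$ are connected. Then $\D(X) \times \R_{>0}$ is the set $C$ of non-zero $\lambda \in \R_{\geq 0}^I$ with $\bigcap_{\lambda_i > 0} D_i \neq \emptyset$.

For $v \in \Val(X)$, let $\lambda_i(v) = -v(z_i)$, where $z_i$ is a local equation of $D_i$ at the center of $v$ on $\bar{X}$. As $\tilde{X} \to X$ is proper, $v$ is in $\Val_{\infty}(X)$ if and only if its center lies in $D$, and in this case $\lambda(v) \in C$. To see that $\lambda_i$ is continuous, choose a line bundle $\mathcal{L}$ such that $\mathcal{L}$ and its subsheaf $\mathcal{L}(-D_i)$ are generated by finitely many non-zero sections $s_k$ and $s'_l$, respectively. Then
\[
\lambda_i(v) = \max_k v(s_k/s_1) - \max_l v(s'_l/s_1).
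\]
Sending $\lambda \in C$ to the monomial valuation with weights $\lambda$ at the generic point of $\bigcap_{\lambda_i > 0} D_i$ defines a continuous right inverse to $v \mapsto \lambda(v)$.
\end{proof}

\subsection{Extending a valuation to a product}

\begin{lemma}\label{gauss}
Let $E$ be a field containing $\C$, let $w \in \Val(E)$, and let $Y$ be an irreducible affine variety over $\C$. Write a non-zero $h \in E \otimes \C[Y]$ as $\sum e_i \otimes b_i$, with the $b_i$ linearly independent over $\C$, and set
\begin{equation}\label{gaussformula}
\hat{w}(h) = \max_i w(e_i).
\end{equation}
Then $\hat{w}$ is a well-defined valuation which extends $w$. It is invariant under all automorphisms of $Y$, and it depends continuously on $w$.
\end{lemma}

\begin{proof}
The complex vectors $(c_i)$ with $w(\sum c_i e_i) < \max_i w(e_i)$ form a proper linear subspace. The $b_i$ are linearly independent, so $(b_i(y))$ avoids this subspace for $y$ in a dense, open subset of $Y$. Therefore $\hat{w}(h) = w(h(y))$ for a general closed point $y \in Y$. This shows that $\hat{w}$ is well-defined, invariant, and a valuation. Continuity is clear from Equation \ref{gaussformula}.
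\end{proof}

\section{Lifting and contracting valuations}\label{contraction}

In this section we prove Theorem \ref{maincone}. We keep the notation of that theorem, and we let $K = \C(X)$. First we lift valuations from $X$ to $R$, then we deform the lifts with $\alpha$ and restrict them back to $X$.

\subsection{A section for the quotient map}

We use the following result \cite[Theorem 1.1]{CGR}.

\begin{theorem}[Chernousov, Gille, Reichstein]\label{CGR}
Let $W$ be a complex linear algebraic group, not necessarily connected. There is a finite subgroup $\Phi \subset W(\C)$ such that $H^1(K, \Phi) \to H^1(K, W)$ is surjective for every field extension $K$ of $\C$.
\end{theorem}

\begin{lemma}\label{finitecover}
There are an irreducible affine variety $Y$, a finite group $\Phi$ acting on $Y$, a Galois extension $E/K$ with group $\Phi$, and an injective algebra map
\begin{equation}
p^*: \C[R] \to (E \otimes \C[Y])^{\Phi}
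\end{equation}
such that $p^*(f) = f \otimes 1$ for all $f \in \C[X]$.
\end{lemma}

\begin{proof}
A general fiber of $R \to X$ contains a closed orbit of maximal dimension, so it consists of this orbit alone. By Luna's slice theorem \cite{Lu}, over a dense open subset of $X$ the quotient map is an \'etale locally trivial $G$-bundle with affine fiber $Y = G/S$. The variety $Y$ is irreducible because $G$ is connected.

The structure group of this bundle is $W = N_G(S)/S$, so the generic fiber of $R \to X$ has the form $P \times^W Y$ for a $W$-torsor $P$ over $K$. By Theorem \ref{CGR}, $P$ is induced from a torsor under a finite subgroup $\Phi \subset W(\C)$. After replacing $\Phi$ with the stabilizer of a connected component, this torsor is $\Spec(E)$ for a Galois extension $E/K$. The generic fiber is then $(\Spec(E) \times Y)/\Phi$. We let $p: \Spec(E) \times Y \to R$ be the resulting dominant morphism.
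\end{proof}

\begin{proposition}\label{section}
The restriction map $\Val(R) \to \Val(X)$ has a continuous section $\sigma$.
\end{proposition}

\begin{proof}
For $v \in \Val(K)$, choose an extension $w \in \Val(E)$ and define
\begin{equation}
\sigma(v)(f) = \hat{w}(p^*f).
\end{equation}
By Lemmas \ref{gauss} and \ref{finitecover}, this is a valuation on $\C[R]$ which restricts to $v$.

We check that it does not depend on $w$. An element $\phi \in \Phi$ acts on $E \otimes \C[Y]$ as $\phi_E \otimes \phi_Y$, and every extension of $v$ to $E$ has the form $w \circ \phi_E$. For a $\Phi$-invariant element $h$ we have
\[
\widehat{w \circ \phi_E}(h) = \hat{w}((\phi_E \otimes 1)h) = \hat{w}((1 \otimes \phi_Y^{-1})h) = \hat{w}(h),
\]
where the last equality is the invariance in Lemma \ref{gauss}.

For continuity, let $v_j \to v$ be a convergent net, and choose extensions $w_j$. For $e \in E^*$, the minimal polynomials of $e$ and $e^{-1}$ over $K$ show that $|w_j(e)|$ is eventually bounded. By Tychonoff's theorem, every subnet of $(w_j)$ has a further subnet which converges pointwise in $[-\infty, \infty]$. The limit is finite on $E^*$, so it is a valuation $w$ extending $v$. Along this subnet $\sigma(v_j) \to \hat{w} \circ p^* = \sigma(v)$. It follows that the whole net $\sigma(v_j)$ converges to $\sigma(v)$.
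\end{proof}

\subsection{Proof of Theorem \ref{maincone}}

For a non-zero $f \in \C[X] \subset \C[R]$ we expand
\begin{equation}
f(\alpha(\rho, t)) = \sum_{j \geq 0} f_j(\rho) t^j, \qquad f_j \in \C[R], \quad f_0 = f.
\end{equation}
The coefficients $f_j$ need not be $G$-invariant, which is the reason for Proposition \ref{section}. For $v \in \Val(X)$ we define two paths, where the maxima run over those $j$ with $f_j \neq 0$:
\begin{align}
H_r(v)(f) &= \max_j \{\sigma(v)(f_j) + jr\}, && r \in [-\infty, \infty),\\
H'_s(v)(f) &= \max_j \{(1-s)\sigma(v)(f_j) + js\}, && s \in [0, 1].
\end{align}
For $r = -\infty$ only the term $j = 0$ is kept, so $H_{-\infty}(v) = v$. Each of the other functions is the pullback of a Gauss valuation on $\C[R][t]$ along the injective algebra map $f \mapsto \sum f_j t^j$. So all of them lie in $\Val(X)$.

For fixed $f$, both expressions are maxima of finitely many continuous functions, and the term $j = 0$ is always present and finite. It follows that $H$ and $H'$ are jointly continuous, including at $r = -\infty$. We have $H_0(v) = H'_0(v)$ and $H'_1(v) = v_{\alpha}$. Following $H_r$ for $r \in [-\infty, 0]$, and then $H'_s$, therefore contracts $\Val(X)$ to the point $v_{\alpha}$.

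Now let $\mathcal{U}$ be an upper cone containing $v_{\alpha}$, and let $v \in \mathcal{U}$. The term $j = 0$ shows that $H_r(v) \geq v$, so $H_r(v) \in \mathcal{U}$ for all $r$. For $s < 1$ we have
\[
H'_s(v) = (1-s)H_{s/(1-s)}(v) \in \mathcal{U},
\]
and $H'_1(v) \in \mathcal{U}$ by assumption. So the contraction preserves $\mathcal{U}$. This proves Theorem \ref{maincone}.

\section{Outer spaces of valuations}\label{outer}

In this section we apply Theorem \ref{maincone} to $R = G^g$, with $g \geq 2$ and $G$ not abelian. A general $g$-tuple is irreducible, so its orbit is closed \cite{Ri}. We construct a family $\alpha$ whose valuation measures word length, and we deduce Theorem \ref{mainouter} and part (1) of Corollary \ref{maincases}.

\subsection{A polynomial family of representations}

Let $x_1, \ldots, x_g$ be the basis of $F_g$. Choose pairwise opposite Borel subgroups $B_1, \ldots, B_g \subset G$, and regular nilpotent elements $N_i \in Lie(B_i)$. We define
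\begin{equation}
\alpha(A_1, \ldots, A_g; t) = (A_1 \exp(tN_1), \ldots, A_g \exp(tN_g)).
\end{equation}
Let $m \geq 1$ be the largest integer such that $N_i^m$ is non-zero on $V$. It does not depend on $i$.

\begin{lemma}\label{rose}
For every $\omega \in F_g$ we have $v_{\alpha}(\tau_{\omega}) = m|\omega|$.
\end{lemma}

\begin{proof}
The semisimple element of a principal $sl_2$-triple acts on $V$ with extreme eigenvalues $\pm m$, each of multiplicity one. It follows that $N_i^m = \xi_i \otimes \eta_i$ has rank one, where $\xi_i \in V$ and $\eta_i \in V^*$ span the $B_i$-stable lines. For $i \neq j$ the groups $B_i$ and $B_j$ are opposite, so $\eta_i(\xi_j) \neq 0$.

We may assume that $\omega \neq 1$ is cyclically reduced. Each letter of $\omega$ contributes a matrix of degree $m$ in $t$. Up to a non-zero scalar, its leading coefficient is $A_iN_i^m$ for the letter $x_i$, and $N_i^mA_i^{-1}$ for the letter $x_i^{-1}$. So the coefficient of $t^{m|\omega|}$ in the trace is a non-zero multiple of a product, with one factor for each pair of cyclically consecutive letters:
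\[
\begin{array}{llcll}
x_i x_j: & \eta_i(A_j \xi_j), & \quad & x_i x_j^{-1}: & \eta_i(\xi_j),\\[2pt]
x_i^{-1} x_j^{-1}: & \eta_i(A_i^{-1} \xi_j), & \quad & x_i^{-1} x_j: & \eta_i(A_i^{-1} A_j \xi_j).
\end{array}
\]
In the right hand column $i \neq j$, because $\omega$ is cyclically reduced. As $V$ is irreducible, every factor is a non-zero function on $G^g$, and so is their product.
\end{proof}

Lemma \ref{rose} places $v_{\alpha}$ in both of the upper cones
\[
\mathcal{O}(g, V) \subset \Val_{\infty}(\X(F_g, G)).
\]
By Theorem \ref{maincone} both are contractible. Together with Proposition \ref{retract}, this proves part (1) of Corollary \ref{maincases}.

\subsection{Proof of Theorem \ref{mainouter}}

An automorphism of $F_g$ changes cyclically reduced lengths by a bounded factor, so $Out(F_g)$ preserves $\mathcal{O}(g, V)$. Let $v \in \mathcal{O}(g, V)$. There are constants $0 < c \leq C$ with
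\[
c|\omega| \leq v(\tau_{\omega}) \leq C|\omega|.
\]
Indeed, we may take for $C$ the largest value of $\sigma(v)$ on a matrix entry of some $A_i^{\pm 1}$. If $\phi$ fixes $v$, then $|\phi(\omega)| \leq (C/c)|\omega|$ for all $\omega$. Only finitely many outer automorphisms satisfy such a bound (see \cite[Section 3]{Mi}), so the stabilizer of $v$ is finite.

Now let $G = SL_2(\C)$ and $V = \C^2$. We give $\hat{O}(g)$ its usual topology, which is the one defined by the length functions $d_{\omega}$. By \cite[Theorem 1.1]{M} there is a continuous map $\Sigma: \hat{O}(g) \to \Val(\X(F_g, SL_2(\C)))$ with
\begin{equation}\label{manon}
\Sigma(T)(\tau_{\omega}) = d_{\omega}(T).
\end{equation}
The length function of a marked metric graph is comparable to word length, so the image of $\Sigma$ lies in $\mathcal{O}(g, V)$.

Conversely, let $v \in \mathcal{O}(g, V)$. By \cite{MS}, the function $\omega \mapsto \max\{0, v(\tau_{\omega})\}$ is the translation length function of an action of $F_g$ on an $\R$-tree. Every non-trivial element moves every point a distance of at least $c$. The minimal invariant subtree is covered by the translates of a finite subtree, and the bound on displacements implies that this compact set meets only finitely many of its translates. So the minimal subtree is simplicial, and the action on it is free and cocompact. It defines a point $\Lambda(v) \in \hat{O}(g)$ with $d_{\omega}(\Lambda(v)) = v(\tau_{\omega})$.

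This formula shows that $\Lambda$ is continuous, and Equation \ref{manon} shows that $\Lambda \circ \Sigma$ is the identity. This completes the proof of Theorem \ref{mainouter}.

\section{Free products}\label{products}

In this section we prove Theorem \ref{mainproduct} and part (2) of Corollary \ref{maincases}. The family $\alpha$ now comes from bending along the free splitting.

\subsection{Proof of Theorem \ref{mainproduct}}

The group $G \times G$ acts on $R = R_1 \times R_2$. The ring $\C[X]$ consists of the invariants of the diagonal subgroup, and $\C[X_1 \times X_2]$ consists of the invariants of the whole group. If $X \to X_1 \times X_2$ is not an isomorphism, then some $f \in \C[X]$ is not invariant under $1 \times G$.

The group $G$ is generated by its center, which acts trivially, and by its one-parameter unipotent subgroups. So one of these subgroups, $u: \C \to G$, moves $f$. We set
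\begin{equation}
\alpha(\rho_1, \rho_2; t) = (\rho_1, u(t)\rho_2 u(t)^{-1}).
\end{equation}
Then $v_{\alpha}(f) > 0$, so $v_{\alpha} \in \Val_{\infty}(X)$. Theorem \ref{maincone} shows that $\Val_{\infty}(X)$ is contractible, and Proposition \ref{retract} shows that $\D(X)$ is contractible.

\subsection{Simple groups}

The irreducible representations form an open subset of $R_1 \times R_2$, and their orbits are closed. So part (2) of Corollary \ref{maincases} follows from Theorem \ref{mainproduct} and the next lemma.

\begin{lemma}
Let $G$ be simple, and let $(\rho_1, \rho_2) \in R_1 \times R_2$ be irreducible. If $X \to X_1 \times X_2$ is an isomorphism, then $\rho_1$ or $\rho_2$ is central.
\end{lemma}

\begin{proof}
Let $Z_i \subset G$ be the centralizer of $\rho_i$, so that $Z_1 \cap Z_2$ is finite. For each $h \in G$, the points $(\rho_1, h\rho_2h^{-1})$ and $(\rho_1, \rho_2)$ have the same image in $X$. The fiber through an irreducible representation is a single orbit, so $h \in Z_1Z_2$. Thus $Z_1 \times Z_2$ acts transitively on $G$ by left and right multiplication, with finite stabilizers. As $G$ is connected, the same is true for the identity component, and the orbit map $Z_1^0 \times Z_2^0 \to G$ is a finite covering.

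Let $K_i \subset Z_i^0$ be a maximal compact subgroup. The groups $\pi_1(K_i)$ are finite, so each $K_i$ is semisimple or trivial. Furthermore,
\[
\pi_3(K_1) \oplus \pi_3(K_2) = \pi_3(G) = \Z,
\]
and the rank of $\pi_3(K_i)$ is the number of simple factors of $K_i$. So one of these groups, say $K_1$, is trivial. Then $K_2$ is homotopy equivalent to a finite cover of the compact form of $G$. It follows that $\dim_{\R} K_2 = \dim_{\C} G$, and therefore $Z_2 = G$.
\end{proof}

\section{Length functions of typical words}\label{lengths}

In this section we prove Theorem \ref{mainlength}. We show that there is a word $\beta$ at which any other word can be cut and reassembled without changing its length function. The argument is a variant of Whitehead's cut vertex lemma \cite{St}, and $\beta$ is analogous to the primitivity blocking words used in \cite{GK}.

\subsection{Cutting at a blocking word}

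We fix a reduced word $\beta \in F_g$ which contains every reduced word of length two as a subword. We view $\partial F_g$ as the set of infinite reduced words. A point of $\partial F_g$ is \emph{ahead} if it begins with $\beta$, and it is \emph{behind} if it does not begin with the first letter of $\beta$.

Let $T$ be the universal cover of a point of $\hat{O}(g)$. The ends of $T$ are identified with $\partial F_g$, so an edge of $T$ defines a partition $\partial F_g = P \sqcup P'$ into non-empty open sets.

\begin{lemma}\label{blocking}
No edge of $T$ separates two points which are ahead, and also separates two points which are behind.
\end{lemma}

\begin{proof}
Call an oriented edge of the Cayley tree \emph{mixed} if the set of ends beyond it meets both $P$ and $P'$. As $P$ and $P'$ are open and closed, only finitely many edges pointing away from the identity are mixed. Let $z$ be the terminal vertex of a farthest such edge, or let $z = 1$ if there are none. Then there are two edges leaving $z$ such that all ends beyond the first lie in $P$, and all ends beyond the second lie in $P'$.

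By the choice of $\beta$, there is a $\gamma \in F_g$ which carries these two edges to consecutive edges of the path $[1, \beta]$. So one of $\gamma P$, $\gamma P'$ contains every point which is ahead, and the other contains every point which is behind. If the lemma failed, each of $P$, $P'$ would meet each of $\gamma P$, $\gamma P'$. This is impossible for the partitions defined by two edges of a tree.
\end{proof}

We call a reduced word $p$ a \emph{piece} if it begins with $\beta$ and the concatenation $p\beta$ is reduced. A concatenation of pieces is again a piece.

\begin{proposition}\label{additive}
For any pieces $p_1, \ldots, p_k$, the following holds on $\hat{O}(g)$:
\begin{equation}
d_{p_1 \cdots p_k} = d_{p_1} + \cdots + d_{p_k}.
\end{equation}
\end{proposition}

\begin{proof}
By induction it suffices to treat two pieces $p, q$. Their attracting fixed points $p^+, q^+ \in \partial F_g$ are ahead, and their repelling fixed points $p^-, q^-$ are behind. Consider the axes of $p$ and $q$ in $T$.

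If the axes are disjoint, then an edge of the bridge between them separates $\{p^+, p^-\}$ from $\{q^+, q^-\}$. If they share an edge and cross it in opposite directions, then this edge separates $\{p^+, q^-\}$ from $\{p^-, q^+\}$. Lemma \ref{blocking} excludes both cases. So the axes meet, and their directions agree on any common edge. In this situation the translation length of $pq$ is the sum of those of $p$ and $q$, see \cite[Section 1]{CM}.
\end{proof}

\subsection{Proof of Theorem \ref{mainlength}}

Let $n$ be the number of letters in $\beta$, and let $r = \lfloor \log L/(4 \log(2g)) \rfloor$. We divide a word of length $L$ into $\lfloor L/r \rfloor$ consecutive windows of length $r$, followed by a remainder. A window is \emph{good} if it contains $\beta$, and we let $b$ be the number of windows which are not good.

Consider a uniformly random reduced word. Whatever letters have been read so far, the next $n + 1$ letters end with $\beta$ with probability at least $(2g)^{-n-1}$. So there is an $a \in (0, \frac{1}{4})$, depending only on $g$, such that for large $L$ a given window fails to be good with probability at most
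\[
\big(1 - (2g)^{-n-1}\big)^{\lfloor r/(n+1) \rfloor} \leq L^{-3a}.
\]
By Markov's inequality, the bound
\begin{equation}\label{fewbad}
rb \leq L^{1-2a}
\end{equation}
fails with probability at most $L^{-a}$. At least half of the reduced words are cyclically reduced, so it fails for a proportion at most $2L^{-a}$ of these.

Let $\omega$ be cyclically reduced and satisfy Inequality \ref{fewbad}. Mark the first copy of $\beta$ in each good window, and cut the cyclic word $\omega$ at the start of each marked copy. This writes a cyclic permutation of $\omega$ as a concatenation of pieces. A piece which runs between two adjacent good windows has length less than $2r$; we call these pieces short. The remaining pieces have total length at most $3r(b+1) \leq 4L^{1-2a}$, and we concatenate them into a single word $q$.

By Proposition \ref{additive}, the function $d_{\omega}$ is determined by $q$ and by the multiplicities of the short pieces. There are at most $(2g)^{2r} \leq \sqrt{L}$ words of length less than $2r$. For large $L$, the number of possibilities for $d_{\omega}$ is therefore at most
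\[
(2g)^{4L^{1-2a} + 1}(L+1)^{\sqrt{L}} \leq \exp(L^{1-a}).
\]

Finally, we discard those of these classes which contain fewer than $(2g-1)^L\exp(-2L^{1-a})$ cyclically reduced words of length $L$. Together they hold at most $(2g-1)^L\exp(-L^{1-a})$ such words, which is a proportion $O(L^{-a})$ of the total. This proves Theorem \ref{mainlength}.

\end{document}
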